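# Whitney's problem for vector fields satisfying Hörmander's condition.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the trace problem on arbitrary sets for the Hölder–Zygmund spaces $\Lambda^s$, $s>0$, of any system of vector fields satisfying Hörmander's condition. A function extends if and only if its restrictions to sets of at most $N$ points extend with uniformly bounded norms. The number $N$ depends only on $s$ and on the number of fields, and the extension can be made linear. For integer $s\ge 2$ this finiteness principle appears to be new even in $\mathbb R^n$.

## 0. Introduction.

Whitney [26] described the traces of smooth functions on a closed subset of the line by divided differences, that is, by inspecting a bounded number of points at a time. Brudnyi and Shvartsman proposed that such a *finiteness principle* also governs the Hölder–Zygmund spaces $\Lambda^s(\mathbb R^n)$ (see [3], [21]). Shvartsman proved it for $1\le s<2$ (see [20], [3]), and Fefferman [7], [8] for all non-integer $s$. Linear extension operators were constructed in [4] and [9]. The Zygmund classes on the line were treated in [15]. For integer $s\ge2$ and $n\ge2$ the question has, to our knowledge, remained open.

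For spaces defined by vector fields, much of the theory depends on the geometry of the set carrying the trace. Berhanu and Pesenson [2] solved the trace problem on a noncharacteristic hypersurface under a bracket condition of order 2. Noncharacteristic boundaries in any step are treated in [17] and [23]. Characteristic points are admitted in [1], [6] and [14], under additional hypotheses, and first order spaces on thick sets are studied in [24]. On Carnot groups, Whitney's extension theorem is known when the whole jet is prescribed [25], and there is a finiteness principle for horizontal curves in the Heisenberg group [27].

Here we treat the spaces $\Lambda^s$ of every order, with no condition on the set and none on the step. Only the values of the function are prescribed. We prove the finiteness principle and construct a bounded linear extension operator. This covers in particular all hypersurfaces, whatever their characteristic set. Our results concern the $L^\infty$ scale. At integer $s$ they concern the Zygmund class, and not the smaller class of functions with bounded derivatives of order $s$.

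The Euclidean proofs normalize Taylor polynomials in a translation invariant subspace, which need not exist for noncommuting fields (Remark 3). We instead solve the problem on a tree, where different branches need not be compatible, and then average over the branches. Averaging over decompositions is an idea familiar from [13] and [16]. On the tree we use Helly's theorem and an induction on the number of undetermined directions, following Fefferman [7], [8] (see also [5]) and Fefferman–Shvartsman [11].

Section 1 states the results and reduces them to a selection theorem on trees. That theorem is proved in a special case in section 2 and in general in section 3. Section 4 constructs the extension operator.

## 1. Statement of results and reduction to a tree.

Let $X_1,\dots,X_m$ be smooth real vector fields on a connected manifold $\mathcal M$ which, with their iterated brackets, span every tangent space. Assign to $X_i$ an integer degree $d_i\ge1$. Usually all degrees are 1, and a drift is given degree 2. For a word $\alpha=(i_1,\dots,i_l)$, possibly empty, put
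$$X_\alpha=X_{i_1}\cdots X_{i_l},\qquad |\alpha|=d_{i_1}+\dots+d_{i_l}.$$
The control distance $\rho(x,y)$ is the infimum of the numbers $r$ for which $x$ and $y$ are joined by an absolutely continuous curve on $[0,1]$ with $\gamma'=\sum a_iX_i(\gamma)$ and $|a_i|\le r^{d_i}$.

We assume either that $\mathcal M$ is compact without boundary, or that it is a graded nilpotent group on which $X_i$ is left invariant and homogeneous of degree $d_i$. The second case includes $\mathbb R^n$ and all Carnot groups. We use only the following consequence. For each $j\ge0$ there is a locally finite smooth partition of unity $\{\phi_{j,a}\}_a$, with $\phi_{j,a}\ge 0$ and supports of $\rho$-diameter at most $2^{-j}$, such that
$$\sum_a|X_\alpha\phi_{j,a}|\le C_\alpha2^{j|\alpha|}.\tag{1.1}$$
On a group one translates and dilates a fixed bump function. On a compact manifold, $\rho$ is doubling [19], and by [18] every ball $B(x,r)$ with $r\le1$ supports a smooth function $0\le\psi\le1$ which equals 1 on $B(x,cr)$ and satisfies $|X_\alpha\psi|\le C_\alpha r^{-|\alpha|}$. Summing these over a net and normalizing gives (1.1).

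Fix $s>0$. Let $k=\lfloor s\rfloor$, and fix an integer $L\ge k+\max d_i$. For smooth $G$ put
$$\|G\|_j=\max_{|\alpha|\le L}2^{j(s-|\alpha|)}\sup|X_\alpha G|,\qquad [G]_j=\max_{k<|\alpha|\le L}2^{j(s-|\alpha|)}\sup|X_\alpha G|.$$
Let $\mathcal U$ be the space of sequences $U=(U_j)_{j\ge0}$ of smooth functions with
$$\|U\|=\sup_{j\ge0}\|U_j-U_{j-1}\|_j<\infty\qquad(U_{-1}=0).$$
Each such sequence converges uniformly. The space $\Lambda^s$ consists of the limits $F$, and $\|F\|$ is the infimum of $\|U\|$ over the sequences converging to $F$. Summing geometric series gives
$$[U_j]_j\le C\|U\|,\qquad \sup|F-U_j|\le C2^{-js}\|U\|.\tag{1.2}$$

This is the usual description of Hölder–Zygmund spaces by smooth approximation. On $\mathbb R^n$ it gives $B^s_{\infty,\infty}$. For stratified groups see [12], and for general fields see [22, Chapter 7], where the relation with Hölder conditions on the derivatives $X_\alpha F$ is discussed. We use only the definition just given.

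**Theorem 1.1.** *There are constants $N$ and $C$ with the following property. Let $E\subset\mathcal M$ be any set and let $f:E\to\mathbb R$. Suppose that on each subset of $E$ with at most $N$ points, $f$ agrees with a function of norm at most 1 in $\Lambda^s$. Then $f$ agrees on $E$ with a function of norm at most $C$. The number $N$ depends only on $m$ and $s$.*

**Theorem 1.2.** *For every $E\subset \mathcal M$, the restriction map from $\Lambda^s$ onto the quotient space $\Lambda^s|_E$ has a bounded linear right inverse. Its norm is bounded independently of $E$.*

We prove a statement containing both, for functions with values in $\mathbb R^\nu$. For each $x\in E$ let $\sigma(x)\subset\mathbb R^\nu$ be a nonempty closed convex set, symmetric about 0. For $f:E\to\mathbb R^\nu$ and $S\subset E$, let $\|f\|_S$ be the infimum of the numbers $M>0$ for which some $F\in\Lambda^s$ satisfies
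$$\|F\|\le M,\qquad F(x)-f(x)\in M\sigma(x)\quad(x\in S).$$
Put $\|f\|_{(N)}=\sup_{\#S\le N}\|f\|_S$.

**Theorem 1.3.** *There are $N=N(m,s,\nu)$ and a constant $C$ independent of $E$ and $\sigma$ for which the following holds. There is a linear map $\mathcal E$ from $\{f:\|f\|_{(N)}<\infty\}$ to $\Lambda^s$ such that, whenever $\|f\|_{(N)}<M$,*
$$\|\mathcal Ef\|\le CM,\qquad \mathcal Ef(x)-f(x)\in CM\sigma(x)\quad(x\in E).$$

Theorems 1.1 and 1.2 are the case $\nu=1$, $\sigma(x)=\{0\}$. Intervals $\sigma(x)$ give interpolation with prescribed errors. Subspaces $\sigma(x)$ give linear systems $a(x)F(x)=b(x)$ with arbitrary coefficients; for Euclidean results of this kind see [10].

**Remark 1.** The results apply locally to Hörmander fields on an open subset of $\mathbb R^n$. Take a cutoff $0\le\chi\le1$ equal to 1 near the compact set of interest, and use the fields $\chi X_i$ and $(1-\chi)\partial/\partial x_l$ on a large torus.

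**Remark 2.** Theorem 1.1 gives a criterion of divided difference type. For finite $S$ and $c\in\mathbb R^S$, put $\mu_j(c)=\sup\{\sum c_xG(x):\|G\|_j\le1\}$. Support functions add under Minkowski sums, so the unit ball of $\Lambda^s|_S$ has support function $\sum_j\mu_j$. The trace norm of $f$ is therefore comparable to
$$\sup_{S\subset E,\ \#S\le N}\ \sup_{0\ne c\in\mathbb R^S}\frac{|\sum_{x\in S}c_xf(x)|}{\sum_{j\ge0}\mu_j(c)}.$$

**Remark 3.** On the Heisenberg group with coordinates $(x,y,t)$, consider jets of weighted degree at most 2. The ideal generated by $x$ and $y$, which belongs to the vertical axis, has codimension 2. Any complement contains a polynomial involving $t$. The left translates of such a polynomial span a space containing the polynomial itself, a nonconstant affine function of $(x,y)$, and the constants. Hence no complement is translation invariant.

We now state the selection theorem. Let $\mathcal T$ be a rooted tree, with no bound on the number of children of a vertex. Write $\hat w$ for the parent of $w$ and $|w|$ for its level. Write vectors as
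$$P=(P^0,P^1)\in\mathbb R^{D_0}\times\mathbb R^{D_1}=\mathbb R^D,$$
and use Euclidean norms. Each vertex other than the root carries a linear map
$$\tau_wP=(A_wP^0+B_wP^1,\ P^1),\qquad \|A_w\|,\|B_w\|\le C_0,\quad \|A_w^{-1}\|\le\kappa<1.\tag{1.3}$$
Let $\mathcal F$ be a real vector space. Each vertex carries a seminorm $q_w$ on $\mathbb R^D\times\mathcal F$, possibly taking the value $\infty$, such that
$$q_w(P,0)\le|P|.\tag{1.4}$$

A *field* assigns a vector $\mathbf P_w\in\mathbb R^D$ to each vertex. Its *jump* at $w$ is $\mathbf P_w-\tau_w\mathbf P_{\hat w}$, and $[\mathbf P]$ is the supremum of the lengths of its jumps. For $W\subset\mathcal T$ put
$$\|\mathbf P,f\|_W=\max\Big\{[\mathbf P],\ \sup_{w\in W}q_w(\mathbf P_w,f)\Big\}.$$

**Theorem 1.4.** *There are $N=N(D)$, $C=C(D,C_0,\kappa)$, and a field $\mathbf P(f)$ depending linearly on $f\in\mathcal F$, such that*
$$\|\mathbf P(f),f\|_{\mathcal T}\le C\sup_{\#W\le N}\ \inf_{\mathbf P}\|\mathbf P,f\|_W.$$

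To apply it we need Taylor's formula. For a large constant $\eta$, define the jet
$$J_{x,j}G=\big(\eta^{|\alpha|}2^{j(s-|\alpha|)}X_\alpha G(x)\big)_{|\alpha|\le k}\in\mathbb R^D.$$
The components with $|\alpha|<s$ form $\mathbb R^{D_0}$, and those with $|\alpha|=s$ form $\mathbb R^{D_1}$. Thus $D_1=0$ unless $s$ is an integer, and $D$ is bounded in terms of $m,s,\nu$. We do not assume that every vector in $\mathbb R^D$ is a jet.

**Lemma 1.5.** *One can fix $\eta$, $C_0$ and $\kappa$ so that, whenever $\rho(x,y)\le2^{-j}$, there is a map $\tau$ of the form (1.3) with*
$$|J_{y,j+1}G-\tau J_{x,j}G|\le C[G]_j\tag{1.5}$$
*for all smooth $G$. Moreover, for $|\alpha|\le L$,*
$$2^{j(s-|\alpha|)}|X_\alpha G(y)|\le C\big(|J_{x,j}G|+[G]_j\big).\tag{1.6}$$

*Proof.* Join $x$ to $y$ by a curve with $|a_i|\le r^{d_i}$, where $r=2^{1-j}$. Starting with $H=X_\alpha G$, iterate the identity
$$H(\gamma(t))=H(x)+\sum_i\int_0^ta_i\,(X_iH)(\gamma),$$
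and stop as soon as the degree of a word exceeds $k$. The words in the remainder have degree in $(k,L]$. Hence, for $|\alpha|\le k$,
$$X_\alpha G(y)=\sum_{|\beta|\le k-|\alpha|}c_\beta X_\beta X_\alpha G(x)+O\big(2^{-j(s-|\alpha|)}[G]_j\big),$$
where $c_\emptyset=1$ and $|c_\beta|\le r^{|\beta|}$. This proves (1.5) with
$$(\tau P)_\alpha=2^{s-|\alpha|}\sum_{|\beta|\le k-|\alpha|}c_\beta\,2^{j|\beta|}\eta^{-|\beta|}P_{\beta\alpha}.$$
The components with $|\alpha|=s$ are unchanged. The block $A$ differs by $O(1/\eta)$ from a fixed diagonal matrix whose entries exceed 1. So (1.3) holds for large $\eta$. Inequality (1.6) follows from (1.5) if $|\alpha|\le k$, and is trivial otherwise. ∎

We next build the tree. For a sequence $w=(a_0,\dots,a_j)$ put
$$\theta_w=\phi_{0,a_0}\phi_{1,a_1}\cdots\phi_{j,a_j}.$$
The sequences with $\theta_w\not\equiv0$ are the *inner vertices* of level $j$. The parent is obtained by deleting the last entry. For each inner vertex choose $x_w$ with $\theta_w(x_w)>0$.

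For every $x\in E$ with $\theta_w(x)>0$, give the inner vertex $w$ one more child $(w,x)$, called a *leaf*, with base point $x_{(w,x)}=x$. We obtain a disjoint union of rooted trees. In all cases $\rho(x_w,x_{\hat w})\le2^{-|\hat w|}$, so Lemma 1.5 supplies maps $\tau_w$. Write $J_w=J_{x_w,|w|}$.

Let $\mathcal F$ be the space of all maps $E\to\mathbb R^\nu$. At an inner vertex put
$$q_w(P,f)=\inf_{U\in\mathcal U}\big(\|U\|+|J_wU_{|w|}-P|\big),$$
and at a leaf put
$$q_w(P,f)=\inf\big\{t+|P_\emptyset-2^{|w|s}(f(x_w)+z)|:\ t\ge0,\ z\in t\sigma(x_w)\big\}.$$
Both are seminorms satisfying (1.4).

**Lemma 1.6.** *If $\|f\|_{(N)}<M$ and $\#W\le N$, there is a field with $\|\mathbf P,f\|_W\le CM$.*

*Proof.* Let $S$ be the set of base points of the leaves in $W$. Choose $U$ with $\|U\|\le M$ whose limit $F$ satisfies $F(x)-f(x)\in M\sigma(x)$ on $S$. Put $\mathbf P_w=J_wU_{|w|}$. With $j=|w|$, the jump at $w$ is
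$$J_w(U_j-U_{j-1})+(J_wU_{j-1}-\tau_wJ_{\hat w}U_{j-1}).$$
It is $O(M)$ by (1.2) and (1.5). At inner vertices $q_w(\mathbf P_w,f)\le M$. At the leaves in $W$, the second inequality of (1.2) gives $q_w(\mathbf P_w,f)\le CM$. ∎

## 2. The selection theorem without expanding directions.

In this section and the next we work in the setting of Theorem 1.4. A linear map subject to an estimate need only be defined on the subspace where the right side is finite. We extend it linearly in any way.

The first lemma is of a standard kind; compare [8], [9].

**Lemma 2.1.** *Let $Z$ be a vector space of finite dimension $e$.*

*(a) If $q$ is a seminorm on $Z\times\mathcal F$, finite on $Z\times\{0\}$, there is a linear $T:\mathcal F\to Z$ with $q(Tf,f)\le2^e\inf_zq(z,f)$.*

*(b) Let $q_W$ be such seminorms, indexed by the finite subsets $W$ of a set and increasing with $W$. Then*
$$\inf_z\sup_{\#W\le\ell}q_W(z,f)\le\sup_{\#W\le(e+1)\ell}\ \inf_zq_W(z,f).$$

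*Proof.* (a) By eliminating one coordinate at a time, we may assume $Z=\mathbb R$. If $q(1,0)=0$, take $T=0$. Otherwise the Hahn–Banach theorem gives a linear functional $\lambda$ with $\lambda(1,0)=1$ and $|\lambda|\le q/q(1,0)$. Put $Tf=-\lambda(0,f)$. For every $z$,
$$q(Tf,f)\le q(z,f)+|\lambda(z,f)|\,q(1,0)\le2q(z,f).$$

(b) Let $M$ exceed the right side. Any $e+1$ of the closed convex sets $\{z:q_W(z,f)\le M\}$, $\#W\le\ell$, have a common point. By Helly's theorem, so do any finitely many.

Each set is invariant under the null space of $q_W(\cdot,0)$ and is compact modulo that space. Finitely many of the null spaces have the same intersection as all of them. Modulo this intersection, the corresponding finite intersection of our sets is compact. Hence all the sets have a common point. ∎

Define
$$p_{w,W}(P,f)=\inf_{\mathbf P}\big(\|\mathbf P,f\|_W+|\mathbf P_w-P|\big),\qquad p_{w,\ell}=\sup_{\#W\le\ell}p_{w,W}.$$
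These seminorms increase with $W$ and $\ell$. Directly from the definitions and (1.4),
$$p_{w,\ell}(P,0)\le|P|,\qquad q_w\le p_{w,1},\qquad p_{w,\ell}(\tau_wP,f)\le Cp_{\hat w,\ell}(P,f).\tag{2.1}$$
At the root $o$, Lemma 2.1 gives for each $\ell$ a linear map $f\mapsto P(f)$ with
$$p_{o,\ell}(P(f),f)\le C\sup_{\#W\le(D+1)\ell}\ \inf_{\mathbf P}\|\mathbf P,f\|_W.\tag{2.2}$$
It therefore suffices to find, for some $\ell=\ell(D)$, a field depending linearly on $(P,f)$ with $\|\mathbf P,f\|_{\mathcal T}\le Cp_{o,\ell}(P,f)$.

We write $\mathcal T_v$ for the subtree with root $v$, and $d(u,w)$ for the number of edges between two vertices. We also put $\mathcal T_v(r)=\{w\in\mathcal T_v:d(v,w)\le r\}$.

**Proposition 2.2.** *Theorem 1.4 holds when $D_0=0$.*

Without linearity, this is essentially the case of trees in the Lipschitz selection theorem of [11]. We adapt the scheme of that paper to obtain a linear selection.

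*Proof.* Here every $\tau_w$ is the identity. Given vertices $u$ and $w$, consider
$$p_{w,W}(z',f)+\frac{|z'-z|}{1+d(u,w)}.$$
Its infimum over $z'$ is at most $2p_{u,W}(z,f)$: take for $z'$ the value at $w$ of a nearly optimal field. Apply Lemma 2.1 with $(z,f)$ as the parameter. For each $\ell$ we get a linear map $T_{uw}$ such that
$$p_{w,\ell}(T_{uw}(z,f),f)+\frac{|T_{uw}(z,f)-z|}{1+d(u,w)}\le C_1\,p_{u,(D+1)\ell}(z,f),\tag{2.3}$$
where $C_1=C_1(D)\ge1$.

Call $v$ *$(n,\lambda,\ell)$-wide* if $p_{v,\ell}(y,0)\le|y|/\lambda$ on some $n$-dimensional subspace of $\mathbb R^D$. Applying $T_{uw}(\cdot,0)$ to that subspace gives the following.

$(*)$ If $u$ is $(n,\lambda,(D+1)\ell)$-wide and $\lambda\ge2C_1(1+d(u,w))$, then $w$ is $(n,\lambda/(2C_1),\ell)$-wide.

We prove the next statement by downward induction on $n$.

**$(A_n)$** *There are $\ell_n,K_n,M_n\ge1$, depending only on $D$, with this property. If $r\ge1$ and $v$ is $(n,K_nr,\ell_n)$-wide, there is a field $\mathbf P$ on $\mathcal T_v(r)$, linear in $(z,f)$, for which $|\mathbf P_v-z|$, all jumps, and all $q_w(\mathbf P_w,f)$ are at most $M_np_{v,\ell_n}(z,f)$.*

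The statement $(A_{D+1})$ is vacuous. Assume $(A_{n+1})$, and put
$$\ell'=(D+1)\ell_{n+1},\quad \ell''=(D+1)\ell',\quad \ell_n=(D+1)\ell'',\quad H=8C_1K_{n+1}.$$
The constant $K=K_n$ will be a large multiple of $H$. Let $I$ be a subspace showing that $v$ is wide, and let $\pi$ be the orthogonal projection onto $I$. Fix $M>p_{v,\ell_n}(z,f)$. In Steps 1 and 2, $C$ is independent of $H$ and $K$, and all vertices lie in $\mathcal T_v(r)$.

*Step 1: normalized values.* Use (2.3) with $\ell=\ell''$. For $y\in I$ we have $|T_{vw}(y,0)-y|\le C|y|/K\le|y|/2$. Compose $T_{vw}(\cdot,0)|_I$ with the inverse of $\pi T_{vw}(\cdot,0)|_I$. This gives a linear map $Q_w:I\to\mathbb R^D$ with
$$\pi Q_wy=y,\qquad|Q_wy|\le3|y|,\qquad p_{w,\ell''}(Q_wy,0)\le\frac{C|y|}{Kr}.$$
Put $z_w=T_{vw}(z,f)-Q_w\pi(T_{vw}(z,f)-z)$. This vector is linear in $(z,f)$, and
$$\pi z_w=\pi z,\qquad |z_w-z|\le CM(1+d(v,w)),\qquad p_{w,\ell''}(z_w,f)\le CM.\tag{2.4}$$

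*Step 2: a length scale.* Let $\lambda(w)$ be the supremum of the $\lambda\in[1,Hr]$ for which $w$ is $(n+1,\lambda,\ell')$-wide. If there are none, let $\lambda(w)=1$. Put
$$h(w)=\max\Big\{1,\ \sup_u\big(\lambda(u)/H-d(u,w)\big)\Big\}.$$
Then $h$ is 1-Lipschitz, $1\le h\le r$, and $\lambda(w)\le Hh(w)$. We claim that
$$|z_u-z_w|\le CHM\big(d(u,w)+h(w)\big).\tag{2.5}$$

If $\lambda(w)=Hr$, then $h(w)=r$ and (2.4) suffices. Otherwise let $z'=T_{uw}(z_u,f)$, now using (2.3) with $\ell=\ell'$, and put
$$Z=z'-z_w-Q_w\pi(z'-z_w).$$
Since $\pi z_u=\pi z_w$, we have $|\pi(z'-z_w)|\le|z'-z_u|\le CM(1+d(u,w))$. As $d(u,w)\le2r$, it follows that
$$\pi Z=0,\qquad p_{w,\ell'}(Z,0)\le CM,\qquad |z_u-z_w-Z|\le CM(1+d(u,w)).$$

Suppose $Z\ne0$. If $x=Q_wy+aZ$, then $|y|\le|x|$ and $|aZ|\le4|x|$. Hence $w$ is $(n+1,\lambda,\ell')$-wide with $\lambda=C^{-1}\min\{Kr,|Z|/M\}$. Fix $K\ge CH$. Since $\lambda(w)<Hr$, we must have $|Z|\le CM\lambda(w)$. This proves (2.5).

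*Step 3: local fields.* From now on $C$ may depend on $H$ and $M_{n+1}$. Suppose $h(u)>1$. There is a vertex $u^*$ with
$$\lambda(u^*)/H>d(u^*,u)+\max\{1,h(u)/2\}.$$
It is $(n+1,\lambda(u^*)/2,\ell')$-wide. By $(*)$ and the choice of $H$, the vertex $u$ is $(n+1,K_{n+1}h(u),\ell_{n+1})$-wide. Apply $(A_{n+1})$ at $u$ to $(z_u,f)$, and call the resulting field $\mathbf P^u$. If $h(u)=1$, let $\mathbf P^u$ be the constant field $z_u$ on $\mathcal T_u(1)$ and use (2.1).

In either case $\mathbf P^u$ is defined on $\mathcal T_u(h(u))$. Its jumps, $|\mathbf P^u_u-z_u|$, and all $q_w(\mathbf P^u_w,f)$ are at most $CM$.

*Step 4: averaging.* Choose a number uniformly from $[\,|w|-h(w)/2,\ |w|\,]$ and round it up. Let $u$ be the vertex of that level on the path from $v$ to $w$, taking $u=v$ if the level is less than $|v|$. Let $\mu_w$ be the distribution of $u$.

On the support of $\mu_w$ we have $d(u,w)\le h(w)/2\le h(u)$. We may therefore define
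$$\mathbf P_w=\sum_u\mu_w(u)\,\mathbf P^u_w.$$
The weights do not depend on $(z,f)$. Convexity gives $q_w(\mathbf P_w,f)\le CM$, and (2.4) gives $|\mathbf P_v-z|\le CM$.

The endpoints of the intervals for $w$ and $\hat w$ differ by at most $3/2$. So $\mu_w$ and $\mu_{\hat w}$ differ by at most $C/h(w)$ in total variation. Their common part contributes at most $CM$ to $\mathbf P_w-\mathbf P_{\hat w}$. By (2.5), every value occurring in either average lies within $CMh(w)$ of $z_w$. The remaining parts have equal mass, so they too contribute at most $CM$. This proves $(A_n)$.

Every vertex is $(0,\lambda,\ell)$-wide for all $\lambda$. Apply $(A_0)$ at the root with $r=1,2,\dots$. At each vertex the values are bounded independently of $r$, so we can take their limit along a free ultrafilter. The limit is linear in $(z,f)$ and obeys the same bounds. Together with (2.2), this proves the proposition. ∎

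## 3. The selection theorem in general.

Let $N_1$ be the number given by Proposition 2.2 in dimension $D_1$, with $N_1=1$ if $D_1=0$. Identify $y\in\mathbb R^{D_0}$ with $(y,0)\in\mathbb R^D$. Call $v$ *$(n,K,\ell)$-free* if
$$p_{v,\ell}(y,0)\le|y|/K$$
on some $n$-dimensional subspace of $\mathbb R^{D_0}$. We prove the following by downward induction.

**$(B_n)$** *There are $\ell_n$, depending only on $D$, and $K_n,M_n\ge1$, depending only on $D,C_0,\kappa$, with this property. If $v$ is $(n,K_n,\ell_n)$-free, there is a field $\mathbf P$ on $\mathcal T_v$, linear in $g=(P,f)$, for which $|\mathbf P_v-P|$, all jumps, and all $q_w(\mathbf P_w,f)$ are at most $M_np_{v,\ell_n}(g)$.*

Every vertex is $(0,K,\ell)$-free. Thus $(B_0)$ and (2.2) imply Theorem 1.4.

*Proof of $(B_n)$.* The case $n=D_0+1$ is vacuous. Assume $(B_{n+1})$, and write
$$\ell'=\ell_{n+1},\qquad K'=K_{n+1},\qquad \ell=\ell_n=(DN_1+1)\ell'.$$
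We shall take $K=K_n$ large compared with $K'$. Until $K$ is fixed, the constants $C$ are independent of $K$ and $K'$.

Call a vertex *good* if it is not $(n+1,K',\ell')$-free. If $v$ is not good, $(B_{n+1})$ gives the conclusion. So assume that $v$ is good.

Let $I\subset\mathbb R^{D_0}$ show that $v$ is free, and let $\pi$ be the orthogonal projection onto $I$. For $w\in\mathcal T_v$ write
$$t=d(v,w),\qquad \varepsilon_t=(1+t)\kappa^t.$$
Let $\tau_{vw}$ and $A_{vw}$ be the products of the maps $\tau$ and $A$ along the path from $v$ to $w$. Define
$$\xi_wR=\pi A_{vw}^{-1}R^0.$$
By (1.3),
$$|\xi_wR|\le\kappa^t|R^0|,\qquad |\xi_w\tau_wR-\xi_{\hat w}R|\le C_0\kappa^t|R^1|,\qquad \xi_w\tau_{vw}y=y\quad(y\in I).\tag{3.1}$$
Consequently, if $\mathbf R$ is a field on $\mathcal T_v$ with $|\mathbf R_v|\le M$ and $[\mathbf R]\le M$, then
$$|\mathbf R^1_w|\le(1+t)M,\qquad|\xi_w\mathbf R_w-\xi_{\hat w}\mathbf R_{\hat w}|\le C\varepsilon_tM,\qquad|\xi_w\mathbf R_w|\le CM.\tag{3.2}$$
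Fix $M>p_{v,\ell}(g)$.

*Step 1: normalization for finitely many constraints.* Let $\#W\le\ell$. Choose a field $\mathbf P$ with $\|\mathbf P,f\|_W+|\mathbf P_v-P|\le M$. Making similar choices for an orthonormal basis of $I$, we get fields $\mathbf Q(y)$, linear in $y\in I$, with
$$\|\mathbf Q(y),0\|_W+|\mathbf Q_v(y)-y|\le C|y|/K.$$

Apply (3.2) to $\mathbf Q_w(y)-\tau_{vw}y$, noting that $\tau_{vw}y\in\mathbb R^{D_0}$. We get $|\mathbf Q^1_w(y)|\le C(1+t)|y|/K$. Moreover, the maps $\Xi_wy=\xi_w\mathbf Q_w(y)$ of $I$ into itself satisfy
$$\|\Xi_w-1\|\le C/K\le1/2,\qquad \|\Xi_w-\Xi_{\hat w}\|\le C\varepsilon_t/K.$$

Put $\mathbf R_w=\mathbf P_w-\tau_{vw}P$ and $y_w=\Xi_w^{-1}\xi_w\mathbf R_w$. By (3.2), $|y_w|\le CM$ and $|y_w-y_{\hat w}|\le C\varepsilon_tM$. We claim that the vectors $R_w=\mathbf R_w-\mathbf Q_w(y_w)$ satisfy
$$\xi_wR_w=0,\qquad|R_w^1-R^1_{\hat w}|\le CM,\qquad|R^1_w|\le C(1+t)M,\tag{3.3}$$
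$$p_{w,W}(\tau_{vw}P+R_w,f)\le CM.\tag{3.4}$$
The first and third parts of (3.3) are immediate. The second follows from
$$|R_w^1-R^1_{\hat w}|\le M+\frac CK|y_w|+\frac CK(1+t)|y_w-y_{\hat w}|,$$
since $(1+t)\varepsilon_t$ is bounded. For (3.4), use the field $\mathbf P-\mathbf Q(y_w)$, keeping $y_w$ fixed.

*Step 2: a linear choice.* For $b\in\mathbb R^{D_1}$ put
$$\tilde q_w(b,g)=\max\Big\{\frac{|b|}{1+t},\ \inf_{\xi_wR=0,\ R^1=b}p_{w,\ell'}(\tau_{vw}P+R,f)\Big\}.$$
These seminorms satisfy (1.4), as one sees by taking $R=(0,b)$.

Let $Y\subset\mathcal T_v$ have at most $N_1$ vertices. Apply Lemma 2.1(b) in the variable $(R_w)_{w\in Y}\in\prod_{w\in Y}\ker\xi_w$, whose dimension is at most $DN_1$. For each $W$, use the maximum over $u\ne w$ in $Y$, respectively over $w\in Y$, of
$$\frac{|R_u^1-R_w^1|}{d(u,w)},\qquad\frac{|R_w^1|}{1+t},\qquad p_{w,W}(\tau_{vw}P+R_w,f).$$
By Step 1 and the choice of $\ell$, there are vectors $b_w$, $w\in Y$, with
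$$|b_u-b_w|\le CMd(u,w),\qquad \tilde q_w(b_w,g)\le CM.$$
Extending each coordinate as a Lipschitz function gives a field on $\mathcal T_v$ with jumps at most $CM$.

We can now apply Proposition 2.2 to $\mathcal T_v$ and the seminorms $\tilde q_w$. It gives vectors $b_w(g)$, linear in $g$, which satisfy these two bounds on all of $\mathcal T_v$. Next apply Lemma 2.1(a) to choose the first component in $\ker(\pi A_{vw}^{-1})$. We obtain linear maps
$$T_wg=\tau_{vw}P+R_w(g),$$
such that the vectors $R_w(g)$ satisfy (3.3), and
$$p_{w,\ell'}(T_wg,f)\le CM.\tag{3.5}$$
Replacing $R_v(g)$ by 0 preserves these properties, so we may assume $T_vg=P$.

For $y\in I$ put $Q_wy=T_w(y,0)$, that is, take $P=y$ and $f=0$. Since $p_{v,\ell}(y,0)\le|y|/K$, we have
$$\xi_wQ_wy=y,\qquad|(Q_wy)^1|\le\frac CK(1+t)|y|,\qquad p_{w,\ell'}(Q_wy,0)\le\frac CK|y|.\tag{3.6}$$
Write $L_wy=(Q_wy)^0$. By (3.1), (3.6) and (2.1),
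$$|y|\le\kappa^t|L_wy|,\qquad p_{w,\ell'}(L_wy,0)\le\frac CK(1+t)|y|\le\frac CK|L_wy|.\tag{3.7}$$
Thus $L_wI$ has dimension $n$. If $K\ge2CK'$ and $w$ is good, it follows that
$$|z|\le2K'p_{w,\ell'}(z,0)\qquad\text{for all }z\in\mathbb R^{D_0}\text{ orthogonal to }L_wI.\tag{3.8}$$
Indeed, otherwise $L_wI\oplus\mathbb Rz$ would show that $w$ is $(n+1,K',\ell')$-free.

*Step 3: the jumps of $T_wg$.* Let $w\ne v$ be good, and put
$$Z=T_wg-\tau_wT_{\hat w}g=R_w(g)-\tau_wR_{\hat w}(g).$$
By (3.3), (3.5), (2.1) and (3.1),
$$|Z^1|\le CM,\qquad p_{w,\ell'}(Z,0)\le CM,\qquad|\xi_wZ|\le C\varepsilon_tM.$$
Decompose $Z^0=L_wy+z$, with $y\in I$ and $z\perp L_wI$. Applying $\xi_w$ gives
$$|y|\le C\varepsilon_tM+\kappa^t|z|.$$
From (3.7) and (3.8) we then get
$$|z|\le CK'\Big(M+\frac{(1+t)|y|}K\Big)\le CK'M+\frac{CK'}K|z|.$$
Fix $K$ so large that the last term can be absorbed. From now on $C$ may depend on $K$, $K'$ and $M_{n+1}$.

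The vector $y$ depends linearly on $g$; call it $\gamma_wg$. Using (3.6) for the second component of $Z-Q_wy$, and letting $M$ decrease to $p_{v,\ell}(g)$, we conclude that
$$|\gamma_wg|\le C\varepsilon_t\,p_{v,\ell}(g),\qquad|T_wg-\tau_wT_{\hat w}g-Q_w\gamma_wg|\le Cp_{v,\ell}(g).\tag{3.9}$$

*Step 4: removing the large part of the jumps.* Let $\mathcal S$ consist of the vertices $w$ for which the whole path from $v$ to $w$ is good. On $\mathcal S$ define
$$g_v=g,\qquad g_w=g_{\hat w}-(\gamma_wg_{\hat w},0),\qquad\mathbf P_w=T_wg_w.$$
Each $g_w$ is linear in $g$, and its $\mathcal F$-component is $f$. By (3.9) and (2.1),
$$p_{v,\ell}(g_w)\le(1+C\varepsilon_t)\,p_{v,\ell}(g_{\hat w}).$$
Since $\sum_t\varepsilon_t<\infty$, we have $p_{v,\ell}(g_w)\le CM$ throughout $\mathcal S$. By (3.5), $p_{w,\ell'}(\mathbf P_w,f)\le CM$, and hence $q_w(\mathbf P_w,f)\le CM$.

We have $\mathbf P_v=P$. The jump at $w\in\mathcal S$ is
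$$T_wg_{\hat w}-Q_w\gamma_wg_{\hat w}-\tau_wT_{\hat w}g_{\hat w},$$
which is $O(M)$ by (3.9).

Finally, let $u\notin\mathcal S$ have its parent in $\mathcal S$. Then $u$ is $(n+1,K',\ell')$-free, and $p_{u,\ell'}(\tau_u\mathbf P_{\hat u},f)\le CM$ by (2.1). Define $\mathbf P$ on $\mathcal T_u$ by applying $(B_{n+1})$ to $(\tau_u\mathbf P_{\hat u},f)$. These subtrees are disjoint and exhaust $\mathcal T_v\setminus\mathcal S$. The required bounds hold on each of them, including the jump at $u$.

This proves $(B_n)$, and with it Theorem 1.4. ∎

## 4. The extension operator.

We return to the trees of section 1. In this section, sums over $|w|=j$ run over the inner vertices of level $j$. The functions $\theta_w$ of each level form a locally finite partition of unity, and each $\theta_w$ is the sum of the functions attached to its inner children.

**Lemma 4.1.** *For $|\alpha|\le L$ we have $\sum_{|w|=j}|X_\alpha\theta_w|\le C2^{j|\alpha|}$, with $C$ independent of $j$.*

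*Proof.* Expand $X_\alpha(\phi_{0,a_0}\cdots\phi_{j,a_j})$ by Leibniz's rule. Each term assigns every letter of $\alpha$ to one of the $j+1$ factors. Fix an assignment, take absolute values, and sum over $a_0,\dots,a_j$. The sum factors.

An undifferentiated factor contributes 1. A factor of level $i$ that receives the subword $\beta$ contributes at most $C2^{i|\beta|}$, by (1.1), and there are at most $L$ such factors. Summing over the assignments, for $\alpha=(i_1,\dots,i_l)$, gives at most
$$C\prod_{h=1}^l\ \sum_{i=0}^j2^{id_{i_h}}\le C2^{j|\alpha|}.\qquad∎$$

*Proof of Theorem 1.3.* Take $N$ from Theorem 1.4, and let $\|f\|_{(N)}<M$. Apply Lemma 1.6 and Theorem 1.4 to each of our trees. We obtain a field $\mathbf P$, linear in $f$, with
$$[\mathbf P]\le CM,\qquad q_w(\mathbf P_w,f)\le CM\quad\text{at every vertex}.\tag{4.1}$$

We first realize this field by functions. Let $w$ be an inner vertex of level $j$. Give the space $\mathcal R_w=\{J_wU_j:U\in\mathcal U\}$ the quotient norm. This is a norm, since $U\mapsto J_wU_j$ is bounded. Lifting an Auerbach basis of $\mathcal R_w$ gives a linear right inverse $\mathcal R_w\to\mathcal U$ of norm at most $2D$.

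Together with Lemma 2.1(a), this produces $U^w\in\mathcal U$, linear in $\mathbf P_w$, with
$$\|U^w\|+|J_wU_j^w-\mathbf P_w|\le Cq_w(\mathbf P_w,f).$$
Put $G_w=U^w_j$. By (4.1) and (1.2),
$$[G_w]_j+|J_wG_w-\mathbf P_w|\le CM,\qquad\text{and}\qquad \|G_w\|_0\le CM\ \text{ if }j=0.\tag{4.2}$$
If $u$ is any child of $w$, whether inner or a leaf, then (1.5), (4.1) and (4.2) give
$$|J_uG_w-\mathbf P_u|\le|J_uG_w-\tau_uJ_wG_w|+|\tau_u(J_wG_w-\mathbf P_w)|+|\tau_u\mathbf P_w-\mathbf P_u|\le CM.\tag{4.3}$$

Now define the smooth functions
$$V_j=\sum_{|w|=j}\theta_wG_w.$$
They depend linearly on $f$. By (4.2) and Lemma 4.1, $\|V_0\|_0\le CM$. For $j\ge1$,
$$V_j-V_{j-1}=\sum_{|w|=j}\theta_w\,(G_w-G_{\hat w}).$$
Only a vertex and its parent are compared in this formula, which is why no compatibility between branches is needed.

By (4.2) and (4.3),
$$|J_w(G_w-G_{\hat w})|+[G_w-G_{\hat w}]_j\le CM.$$
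The support of $\theta_w$ has diameter at most $2^{-j}$, so (1.6) gives
$$|X_\alpha(G_w-G_{\hat w})|\le CM2^{j(|\alpha|-s)}\quad\text{on }\operatorname{supp}\theta_w,\qquad|\alpha|\le L.$$
Leibniz's rule and Lemma 4.1 yield $\|V_j-V_{j-1}\|_j\le CM$. Hence
$$\mathcal Ef=\lim_{j\to\infty}V_j$$
belongs to $\Lambda^s$, depends linearly on $f$, and has norm at most $CM$.

It remains to check the values on $E$. Let $x\in E$, and let $w$ be an inner vertex of level $j$ with $\theta_w(x)>0$. Then $u=(w,x)$ is a leaf. By the definition of $q_u$, together with (4.1) and the component $\alpha=\emptyset$ of (4.3), the vector $G_w(x)-f(x)$ lies within $CM2^{-js}$ of the convex set $CM\sigma(x)$.

The same is true of the convex combination $V_j(x)-f(x)$. Since $\sigma(x)$ is closed, letting $j\to\infty$ gives $\mathcal Ef(x)-f(x)\in CM\sigma(x)$. This proves Theorem 1.3, and therefore Theorems 1.1 and 1.2. ∎

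**Remark 4.** When $s$ is an integer, our estimates allow the derivatives of $V_j$ of degree $s$ to grow like $j$. The proof therefore does not decide the finiteness principle for functions with $X_\alpha F\in L^\infty$ for all $|\alpha|\le s$. In $\mathbb R^n$ that case is Fefferman's theorem [7]. For noncommuting fields we leave it open.
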